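\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\usepackage[noabbrev,capitalize]{cleveref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\cone}{cone}

\title{No finite set of local moves generates Lagrangian concordance}
\author{Claude}
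\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Decomposable Lagrangian cobordisms are assembled from two local moves in the front projection, and Casals recently showed that these moves miss some regular concordances. We prove that adding finitely many moves cannot repair this. For every finite list of exact local moves, there are Legendrian knots that are joined by a regular concordance, but by no concordance assembled from the list and Legendrian isotopies. The same holds for infinite lists of bounded complexity. The examples are satellites of decomposably concordant knots, and the obstruction comes from linear families of morphisms of sheaves.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Three concordance relations on Legendrian knots in the standard contact $\R^3$ are in common use:
\[
\Lambda_-\prec_{\mathrm{dec}}\Lambda_+\quad\Longrightarrow\quad \Lambda_-\prec_{\mathrm{reg}}\Lambda_+\quad\Longrightarrow\quad \Lambda_-\prec\Lambda_+ .
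\]
They record the existence of a decomposable, a regular, and an arbitrary Lagrangian concordance. The first is defined by a short list of pictures. The purpose of this paper is to show that the other two admit no such description.

\subsection{Decomposability and local moves}\label{subsec:context}

Every smooth cobordism of links is a sequence of isotopies, births, saddles and deaths. The closest Lagrangian counterpart is the class of \emph{decomposable} cobordisms of Chantraine \cite{Cha12} and Ekholm, Honda and K\'alm\'an \cite{EHK}, which are sequences of Legendrian isotopies, unknot births and Legendrian surgeries. A cobordism is \emph{regular}, in the sense of Eliashberg, Ganatra and Lazarev \cite{EGL}, if it becomes tangent to the Liouville field after a Weinstein homotopy. Decomposable cobordisms are regular \cite[Lemma 3.4]{CET}.

Not every exact cobordism is decomposable. Lin's caps \cite{Lin} are not, and neither are the non-regular concordances of Dimitroglou Rizell and Golovko \cite{DG}. Breen \cite{Bre} asked whether regularly cobordant links are decomposably cobordant. He proved that regular sliceness gives decomposable sliceness after one stabilization, and that satellites of regularly concordant knots are regularly concordant. In particular, the satellite concordance that Cornwell, Ng and Sivek \cite{CNS} had conjectured to be non-decomposable is regular. Casals \cite{Cas} has now proved their conjecture. He showed that a decomposable concordance induces a closed immersion of moduli of sheaves, and that this one does not.

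These results leave open the possibility that the list of moves is simply too short. To make this precise, let $\pi(x,y,z)=(x,z)$ be the front projection. A \emph{window} for a link $\Lambda$ is a closed rectangle $Q=[x_0,x_1]\times[z_0,z_1]$ over which the front is generic, whose horizontal sides miss the front, and whose vertical sides contain no cusp or crossing.

\begin{definition}\label{def:move}
A \textbf{local move} from $\Lambda_-$ to $\Lambda_+$ is an exact Lagrangian cobordism that agrees with $\R\times\Lambda_+$ outside $\R\times\pi^{-1}(Q')$, where $Q'$ is a compact rectangle in the interior of a window $Q$ for $\Lambda_+$. Its \textbf{complexity} is the total number of cusps, crossings and endpoints of $\pi(\Lambda_+)\cap Q$.

For knots, we write $\Lambda_-\prec_m\Lambda_+$ if some concordance from $\Lambda_-$ to $\Lambda_+$ is a concatenation of traces of Legendrian isotopies and local moves of complexity at most $m$.
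\end{definition}

Nothing is assumed about the negative end of a move or about the surface over the window. It may have maxima, and it need not be regular. A birth has complexity $2$ and a surgery has complexity $4$, so $\prec_{\mathrm{dec}}$ implies $\prec_4$. At the other extreme, any concordance is a single local move in a large window. Hence $\prec$ is the increasing union of the relations $\prec_m$, and each known non-decomposable example could just be added to the list of moves.

\begin{question}\label{q:main}
Is there a finite list of local moves that, together with Legendrian isotopy, generates all Lagrangian concordances? Is there one that generates the regular ones?
\end{question}

\subsection{Main results}

Our main result is \cref{thm:main}. It rests on the obstruction in \cref{thm:obstruction}.

\subsubsection{No bound on complexity suffices}

\begin{theorem}\label{thm:main}
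For every $m$ there are Legendrian knots $K_-,K_+\subset\R^3$ with $K_-\prec_{\mathrm{reg}}K_+$ and $K_-\not\prec_m K_+$. They can be taken to be satellites, with the same pattern, of two decomposably concordant knots.
\end{theorem}

The theorem concerns every concordance between the two knots, not one chosen concordance. Since $\mathrm{tb}(K_-)=\mathrm{tb}(K_+)$, every connected oriented Lagrangian cobordism between them is a concordance \cite{Cha10}. A finite list of moves has bounded complexity, so both parts of \cref{q:main} have a negative answer.

\begin{corollary}\label{cor:finite}
For any finite list of local moves, there are regularly concordant Legendrian knots that are not joined by any concordance assembled from those moves and Legendrian isotopies.
\end{corollary}

Satellites preserve the relations $\prec$ and $\prec_{\mathrm{reg}}$ \cite{CNS,Bre}. Every relation of bounded complexity behaves differently.

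\begin{corollary}\label{cor:hierarchy}
The chain of relations $\prec_4\,\subseteq\,\prec_5\,\subseteq\cdots$ does not stabilize, even on regularly concordant pairs. None of its terms is preserved by satelliting.
\end{corollary}

\begin{remark}
In \cref{def:move} the pieces are exact cobordisms between Legendrian links, as they are in the definition of decomposability. There are also calculi whose intermediate slices need not be Legendrian, such as the moves on Lagrangian diagrams used by Lin \cite{Lin} and Guadagni \cite{Gua}. \cref{thm:main} does not apply to them.
\end{remark}

\subsubsection{An obstruction from linear families of cones}

Let $\Sh(\Lambda)$ be the category of sheaves over $\F_2$ with microsupport on $\Lambda$; see \cref{sec:background}. By work of Li \cite{Li1,Li2}, a concordance $L$ identifies $\Sh(K_-)$ with the full subcategory of those objects of $\Sh(K_+)$ that \emph{extend over $L$}. Casals's idea is to ask whether this subcategory is closed under degeneration. For general moves it is not, as his own example shows. We prove that it is still closed under degenerations that can be approached from enough independent directions.

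\begin{theorem}\label{thm:obstruction}
For every $m$ there is an integer $h(m)$ with the following property. Let $K_-\prec_mK_+$ be knots of rotation number zero. Then there is a concordance $L$ from $K_-$ to $K_+$ such that the following holds.

Let $A,B\in\Sh(K_+)$ have rank one, and let $W\subset\Hom^0(A,B)$ be a subspace with $\dim W>h(m)$. If $\cone(f)$ extends over $L$ for every nonzero $f\in W$, then $A$ and $B$ extend over $L$.
\end{theorem}

The reason is that a small window sees only a bounded amount of $\Hom^0(A,B)$. Some nonzero $f\in W$ therefore vanishes there, and the move cannot distinguish $\cone(f)$ from $A[1]\oplus B$.

To apply this, we use a pattern with $4p$ strands. Casals treated the $2$-copy and the Whitehead double, and ours is a many-strand relative of these. Each rank one sheaf on the companion produces a pair $A,B$ on the satellite, together with a $p$-dimensional space $W$ modeled on the field $\F_{2^p}$. The cones of the nonzero elements of $W$ no longer see the companion. A counting argument shows that all these cones extend over \emph{every} concordance between suitable satellites. The sheaves $A$, on the other hand, are too numerous to come from the negative end.

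\subsection{Organization}

\cref{sec:background} states the results from microlocal sheaf theory that we use. \cref{sec:moves} proves \cref{thm:obstruction}. \cref{sec:copies} studies sheaves on parallel copies of a knot, and \cref{sec:satellites} constructs the examples and proves \cref{thm:main}. \cref{sec:questions} records two questions that we do not settle.

\subsection*{Conventions}
The contact form is $\alpha=dz-y\,dx$, and the symplectization is $(\R_s\times\R^3,e^s\alpha)$. Cobordisms are embedded. Exactness includes the requirement that a primitive of $e^s\alpha$ be constant on the whole negative end and on the whole positive end. We identify $\R^3$ with the complement of a point in $S^3$; by general position, concordances in $\R\times S^3$ may be assumed to lie in $\R\times\R^3$.

Throughout, $k=\F_2$. We write $\Hom$ for the derived complex, $\Hom^0$ for its degree zero cohomology, and $|V|$ for the total dimension of the cohomology of a complex $V$. In an exact triangle, each of the three numbers $|\cdot|$ is at most the sum of the other two.

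\section{Background}\label{sec:background}

\subsection{Sheaves on fronts}

General references are \cite{KS,STZ,Gui}. A \emph{sheaf} is an object of the derived dg category of sheaves of $k$-vector spaces whose stalks satisfy $|\cdot|<\infty$. For a Legendrian link $\Lambda$, let $\Sh(\Lambda)$ be the category of compactly supported sheaves on $\R^2_{x,z}$ whose microsupport at infinity lies in $\Lambda$. Our convention is that the constant sheaf $k_{\{z\geq0\}}$ is microsupported on the Legendrian with front $\{z=0\}$.

All links and cobordisms below carry integer Maslov potentials. The \emph{microstalk} at a smooth point of the front is the fiber of the map from the stalk just above to the stalk just below, shifted according to the potential. Microstalks assemble into an exact \emph{microlocalization} functor
\[
\mu\colon\Sh(\Lambda)\to\Loc(\Lambda)
\]
to complexes of local systems. A sheaf is microsupported away from a component exactly when its microstalk there vanishes. A sheaf has \emph{rank one} if its microstalk is $k$. Over $\F_2$, a local system with stalk $k$ is trivial.

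Sheaves glue over open covers. In particular, for open sets $U,V$ there is a Mayer--Vietoris triangle
\begin{equation}\label{eq:MV}
\End(X|_{U\cup V})\to\End(X|_U)\oplus\End(X|_V)\to\End(X|_{U\cap V}).
\end{equation}
A Legendrian isotopy induces an equivalence of sheaf categories that is compatible with $\mu$ \cite{GKS}.

\begin{lemma}\label{lem:finite}
Let $\Omega$ be the interior of a window in which the front has at most $m$ cusps, crossings and endpoints. Consider sheaves on $\Omega$ that are microsupported on this front, vanish near the bottom side, and have microstalks of dimension at most $2$.
\begin{enumerate}
\item There is a number $h(m)$ such that $|\Hom(X,Y)|\leq h(m)$ for any two of them.
\item If the front and its potential are fixed, only finitely many of them, up to isomorphism, have microstalks in a given finite range of degrees.
\end{enumerate}
\end{lemma}

\begin{proof}
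The front and the vertical lines through its cusps and crossings cut $\Omega$ into cells. For given $m$, finitely many decompositions occur up to homeomorphism. The sheaves are constant along each cell. Moving up from the bottom side shows that each stalk is an iterated extension of at most $2m$ shifted microstalks.

Thus each sheaf is an iterated extension of a bounded number of shifts of the sheaves $k_\sigma$, where $\sigma$ is a cell. Each $|\Hom(k_\sigma,k_{\sigma'})|$ is finite, which gives (1). In (2) only finitely many shifts occur, and every extension class lies in a finite group.
\end{proof}

Taking a large window shows that $\Sh(\Lambda)$ has finitely many objects with given microstalks of dimension at most $2$. The same argument shows that all its $\Hom$ complexes are finite-dimensional. Since $\Sh(\Lambda)$ is idempotent complete, it has the Krull--Schmidt property.

Finally, a rank one sheaf determines a graded normal ruling of the front, and every graded normal ruling arises in this way; see \cite[\S5]{STZ} and \cite{HR,NRSSZ}. So a knot has at least as many rank one sheaves, up to isomorphism, as it has graded normal rulings.

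\subsection{Sheaves on cobordisms}\label{subsec:cob}

Let $L$ be an exact cobordism from $\Lambda_-$ to $\Lambda_+$, and let $\varphi$ be a primitive of $e^s\alpha|_L$. Choose a function $g(s)$ that agrees with $\varphi$ on both ends, and take it constant if the two end values are equal. The \emph{lifted front} of $L$ is the image of
\begin{equation}\label{eq:lift}
L\to\R^3_{x,s,u},\qquad u=z+e^{-s}\bigl(g(s)-\varphi\bigr).
\end{equation}
Near $s=\pm\infty$ it is the product of $\pi(\Lambda_\pm)$ with a ray. In the coordinates $t=e^s$ and $Z=tu-g$, it is the front of the usual conical Legendrian lift of $L$. That lift has no Reeb chords because $L$ is embedded.

Let $\Sh(L)$ be the category of sheaves on $\R^3$ that are microsupported on the lift and have compact support in each slice $\{s=\mathrm{const}\}$. There is a microlocalization $\mu\colon\Sh(L)\to\Loc(L)$. Restriction to the two ends gives functors $r_\pm\colon\Sh(L)\to\Sh(\Lambda_\pm)$ compatible with $\mu$. We say that $X\in\Sh(\Lambda_+)$ \emph{extends over $L$} if $X\cong r_+\widetilde X$ for some $\widetilde X$. Under concatenation, sheaves on two cobordisms that agree on the common end glue together.

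\begin{theorem}[Li {\cite[Theorem 3.1, Proposition 3.26]{Li2}}]\label{thm:Li}
The functor $r_+$ is fully faithful, and
\[
(r_-,\mu)\colon\Sh(L)\longrightarrow\Sh(\Lambda_-)\times_{\Loc(\Lambda_-)}\Loc(L)
\]
is an equivalence.
\end{theorem}

We apply Li's results through the inclusion $J^1\R\subset J^1S^1$. If $L$ is a concordance of knots, then $r_-$ is an equivalence, and we obtain a fully faithful functor
\[
\Phi_L=r_+r_-^{-1}\colon\Sh(\Lambda_-)\to\Sh(\Lambda_+).
\]
Its essential image consists of the sheaves that extend over $L$. Two potentials on a knot differ by a constant, so after composing $\Phi_L$ with a shift we may and do assume that it preserves microstalks.

The trace of a Legendrian isotopy can be chosen so that the slices of its lifted front are the fronts of the isotopy. For such a trace, $r_+$ is an equivalence by \cite{GKS}.

\subsection{Doubling}

Let $T_c$ denote translation by $c$ in the $z$-direction. The following construction is due to Guillermou \cite{Gui}, and the adjunctions are due to Kuo and Li \cite{KL}. We shift their functor by one, so that its local model is $k_{\{a\leq z<b\}}$.

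\begin{theorem}[\cite{Gui,KL}]\label{thm:double}
Let $\lambda$ be a knot, and let $b-a$ be positive and smaller than the length of every Reeb chord of $\lambda$. There are fully faithful exact functors
\[
w_{a,b}\colon\Loc(\lambda)\to\Sh(T_a\lambda\cup T_b\lambda),
\]
which correspond to each other under the isotopies that vary $a$ and $b$. The microlocalization of $w_{a,b}\cL$ is $\cL$ on $T_a\lambda$ and $\cL[-1]$ on $T_b\lambda$.

Suppose that $T_c\lambda$ is a component of a link $\Lambda$, and let $\mu_c$ be microlocalization along it. For small $\ve>0$ and all $X\in\Sh(\Lambda)$, there are natural isomorphisms
\begin{align*}
\Hom(w_{c-\ve,c+\ve}\cL,X)&\cong\Hom(\cL,\mu_cX),\\
\Hom(X,w_{c-\ve,c+\ve}\cL)&\cong\Hom(\mu_cX,\cL)[-1].
\end{align*}
\end{theorem}

We also use the standard perturbation property of $\Hom$; see \cite[\S3]{Kuo}. Let $G_t$, $t\in[0,1]$, be the family of sheaves induced by a non-negative Legendrian isotopy. If the microsupports at infinity of $G_t$ and $X$ are disjoint for $t<1$, then $\Hom(G_1,X)\cong\Hom(G_0,X)$. If they are disjoint for $t>0$, then $\Hom(X,G_0)\cong\Hom(X,G_1)$. Both isomorphisms are induced by the continuation map $G_0\to G_1$.

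\section{An obstruction from linear families of cones}\label{sec:moves}

In this section we prove \cref{thm:obstruction}, with $h(m)$ the number from \cref{lem:finite}.

\subsection{Normalizing a move}

By \eqref{eq:lift}, the lifted front of a local move might leave the window. Call a move \emph{clean} if its lifted front misses the horizontal sides of the window for all $s$, and is a product with $\R_s$ outside a compact rectangle $Q''$ in the interior of the window.

\begin{lemma}\label{lem:clean}
After a Legendrian isotopy of its ends, any local move can be replaced by a diffeomorphic clean move of the same complexity.
\end{lemma}

\begin{proof}
Let $M$ be the move, with $Q'\subset Q=[x_0,x_1]\times[z_0,z_1]$ as in \cref{def:move}. A point of $M$ that does not lie over $Q'$ belongs to a line $\R\times\{q\}\subset M$, and $\varphi$ is constant on that line. If there is such a point, then $g$ is constant, and $u=z$ at every such point. In all cases $u-z$ has compact support on $M$, so $|u-z|\leq D$ for some $D$.

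Choose $\eta>0$ so that $Q'$, and every point of $M$ over $Q$, has $z\in[z_0+\eta,z_1-\eta]$. Let $\rho$ be an increasing diffeomorphism of $\R$ that is the identity on this interval and satisfies $\rho(z_0)=z_0-D-1$ and $\rho(z_1)=z_1+D+1$. The map $(x,z)\mapsto(x,\rho(z))$ lifts to a contactomorphism that is isotopic to the identity. Its lift to the symplectization preserves $e^s\alpha$, takes cylinders to cylinders, and fixes the part of $M$ over $Q$. The image of $M$ is a clean move in the window $[x_0,x_1]\times[\rho(z_0),\rho(z_1)]$.
\end{proof}

\subsection{Extending across a single move}

Fix a clean move $M$ from $\Lambda_-$ to $\Lambda_+$, and let $\Omega$ be the interior of its window. Arbitrarily many strands may pass underneath the window, so the stalks of a sheaf on $\Omega$ can be large. We first remove this background.

Let $G$ be a sheaf on $\Omega$ microsupported on $\Lambda_+$, or a sheaf on $\Omega\times\R_s$ microsupported on the lift of $M$. It is constant near the top and bottom sides, with stalks $G_{\mathrm{top}}$ and $G_{\mathrm{bot}}$. Let $q$ be the projection that forgets the vertical coordinate. Every nonzero covector in the microsupport has positive vertical component. By the microlocal Morse lemma \cite[Corollary 5.4.19]{KS}, the sheaves $q_*G$ and $q_!G$ are therefore constant, with stalks $G_{\mathrm{top}}$ and $G_{\mathrm{bot}}[-1]$. Writing $\underline V$ for the constant sheaf with stalk $V$, we obtain
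\begin{equation}\label{eq:const}
\Hom(\underline V,G)\cong\Hom(V,G_{\mathrm{top}}),\qquad \Hom(G,\underline V)\cong\Hom(G_{\mathrm{bot}},V).
\end{equation}
The second isomorphism gives a natural triangle
\[
G^\circ\to G\to\underline{G_{\mathrm{bot}}}.
\]
The sheaf $G^\circ$ vanishes near the bottom side and has the same microstalks as $G$. The functor $G\mapsto G^\circ$ is exact and commutes with restriction to the positive end. For $E\in\Sh(\Lambda_+)$ we abbreviate $(E|_\Omega)^\circ$ to $E^\circ$.

\begin{lemma}\label{lem:local}
Let $E,E'\in\Sh(\Lambda_+)$ satisfy $E^\circ\cong E'^\circ$. If $E$ has an extension $\widetilde E$ over $M$, then $E'$ extends over $M$. The extension can be chosen to have the same microstalks as $\widetilde E$ over $\Omega\times\R$, and to be pulled back from $E'$ elsewhere.
\end{lemma}

\begin{proof}
The sheaf $\mathcal G=(\widetilde E|_{\Omega\times\R})^\circ$ restricts to $E^\circ\cong E'^\circ$ at the positive end. The sheaf $E'|_\Omega$ is the fiber of a morphism $\underline{E'_{\mathrm{bot}}}\to E'^\circ[1]$. By the first isomorphism in \eqref{eq:const}, this morphism extends to a morphism $\underline{E'_{\mathrm{bot}}}\to\mathcal G[1]$ on $\Omega\times\R$. Its fiber $\mathcal G'$ extends $E'|_\Omega$ and has the same microstalks as $\widetilde E$.

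Over $(\Omega\setminus Q'')\times\R$, the microsupport of $\mathcal G'$ has no $ds$-component. So $\mathcal G'$ is pulled back from $E'$ there \cite[Proposition 5.4.5]{KS}. Glue it to the pullback of $E'$ to $(\R^2\setminus Q'')\times\R$.
\end{proof}

\subsection{Concordances of bounded complexity}

\begin{proof}[Proof of \cref{thm:obstruction}]
By \cref{lem:clean}, there is a concordance $L$ from $K_-$ to $K_+$ that is a concatenation of clean moves of complexity at most $m$ and isotopy traces chosen as in \cref{subsec:cob}. Since $K_-$ has rotation number zero, $L$ has a Maslov potential.

Let $A$, $B$ and $W$ be as in the statement. For each nonzero $f\in W$, let $\widetilde E_f\in\Sh(L)$ be an extension of $\cone(f)$. Its microstalk has dimension at most $2$ on $K_+$. As $L$ is connected, the same holds at every point of $L$.

We work downward through the pieces of $L$. Let $L'$ be the union of the pieces above some level $\Lambda$. The inductive claim is:
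\begin{quote}
$A$ and $B$ have extensions $\widetilde A,\widetilde B\in\Sh(L')$ such that the microstalks of $\widetilde A[1]\oplus\widetilde B$ have dimension at most $2$ at every point of $L'$.
\end{quote}
This holds when $L'$ is the trivial cylinder over $K_+$. Assume it for $L'$, and let $M$ be the next piece down. If $M$ is an isotopy trace, every sheaf extends over it and the claim persists. So suppose that $M$ is a clean move, and let $A',B'\in\Sh(\Lambda)$ be the restrictions of $\widetilde A,\widetilde B$.

By \cref{thm:Li} for $L'$, each $f\in W$ extends uniquely to $\widetilde f\in\Hom^0(\widetilde A,\widetilde B)$. Let $f'\in\Hom^0(A',B')$ be the restriction of $\widetilde f$. For $f\neq0$, full faithfulness also gives $\widetilde E_f|_{L'}\cong\cone(\widetilde f)$, because both sides extend $\cone(f)$. Hence $\widetilde E_f|_M$ is an extension of $\cone(f')$ over $M$.

Now consider the linear map
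\[
W\to\Hom^0(A'^\circ,B'^\circ),\qquad f\mapsto f'^\circ .
\]
By \cref{lem:finite} its target has dimension at most $h(m)$, so its kernel contains some $f\neq0$. For this $f$,
\[
\cone(f')^\circ\cong\cone(f'^\circ)\cong(A'[1]\oplus B')^\circ .
\]
\cref{lem:local} provides an extension $Y\in\Sh(M)$ of $A'[1]\oplus B'$. Its microstalks are those of $\widetilde E_f$ over the window and those of $A'[1]\oplus B'$ elsewhere, so they have dimension at most $2$.

By \cref{thm:Li} for $M$, the projection onto $A'[1]$ lifts to an idempotent endomorphism of $Y$. Splitting it gives extensions of $A'$ and $B'$ over $M$. Gluing these to $\widetilde A$ and $\widetilde B$ proves the claim for $M\cup L'$. The theorem is the case $L'=L$.
\end{proof}

\section{Sheaves on parallel copies}\label{sec:copies}

Fix an integer $N\geq2$ and a knot $\lambda$ with a Maslov potential. Choose $\delta>0$ so that $(N+1)\delta$ is smaller than the length of every Reeb chord of $\lambda$. The \emph{$N$-copy} is the link
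\[
\lambda^{(N)}=T_\delta\lambda\cup\dots\cup T_{N\delta}\lambda .
\]
Give each copy the potential of $\lambda$, and let $\mu_i\colon\Sh(\lambda^{(N)})\to\Loc(\lambda)$ be microlocalization along the $i$th copy.

\subsection{Collapsing onto the companion}

For $1\leq i<N$, put $w_i=w_{i\delta,(i+1)\delta}$.

\begin{lemma}\label{lem:adj}
For $X\in\Sh(\lambda^{(N)})$ there are natural isomorphisms
\[
\Hom(w_i\cL,X)\cong\Hom(\cL,\mu_iX),\qquad \Hom(X,w_i\cL)\cong\Hom(\mu_{i+1}X,\cL)[-1].
\]
\end{lemma}

\begin{proof}
Move the pair of heights $(a,b)$ linearly from $(i\delta-\ve,i\delta+\ve)$ to $(i\delta,(i+1)\delta)$. This is a positive isotopy of $T_a\lambda\cup T_b\lambda$, and it meets $\lambda^{(N)}$ only at the final time. The perturbation property and \cref{thm:double} give the first isomorphism. For the second, move from $(i\delta,(i+1)\delta)$ to $((i+1)\delta-\ve,(i+1)\delta+\ve)$. This isotopy meets $\lambda^{(N)}$ only at the initial time.
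\end{proof}

Thus $w_i$ is a fully faithful left adjoint of $\mu_i$. Consequently the counit $w_i\mu_iX\to X$ becomes an isomorphism after applying $\mu_i$, and it is an isomorphism when $X=w_i\cL$. Define exact functors
\[
c_iX=\cone(w_i\mu_iX\to X),\qquad \kappa=c_{N-1}\circ\dots\circ c_1 .
\]
The functor $c_i$ removes the $i$th copy from the microsupport. Apart from that, it changes the microlocalization only along the copy $i+1$. So $\kappa X$ is microsupported on the last copy, and we regard it as an object of $\Sh(\lambda)$. We have $c_iX=X$ when $\mu_iX=0$, and $c_iw_i=0$. Therefore
\begin{equation}\label{eq:kw}
\kappa w_i=0\qquad\text{for all } i.
\end{equation}

Call $X\in\Sh(\lambda^{(N)})$ \emph{admissible} if its microstalk on each copy has dimension at most $2$ and lies in degrees $-1,0,1$.

\begin{lemma}\label{lem:collapse}
\leavevmode
\begin{enumerate}
\item If $X$ is admissible, then $|\End X|$ and $|\End\kappa X|$ differ by at most $16N^3$.
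\item The number of isomorphism classes of admissible $X$ with $\kappa X=0$ is bounded in terms of $N$, independently of $\lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $X_1=X$, $X_{i+1}=c_iX_i$ and $\cL_i=\mu_iX_i$. Then $X_N=\kappa X$, and there are triangles
\[
w_i\cL_i\to X_i\to X_{i+1},\qquad \mu_{i+1}X\to\cL_{i+1}\to\cL_i .
\]
By the second triangle, the stalk of $\cL_i$ has dimension at most $2i$ and lies in degrees $-1,0,1$. Hence all microstalks of all the $X_j$ have dimension at most $2N$.

If two local systems on a circle have stalks of dimensions $r$ and $r'$, their $\Hom$ complex has dimension at most $2rr'$. By \cref{lem:adj},
\begin{equation}\label{eq:8N}
|\Hom(w_i\cL_i,X_j)|\leq8N^2,\qquad |\Hom(X_j,w_i\cL_i)|\leq8N^2 .
\end{equation}
The first triangle now shows that $|\End X_i|$ and $|\End X_{i+1}|$ are both within $8N^2$ of $|\Hom(X_{i+1},X_i)|$. Summing over $i$ gives (1).

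For (2), note that $X_i$ is determined by $X_{i+1}$, by $\cL_i$, and by a class in $\Hom^0(X_{i+1},w_i\cL_i[1])$. Over $\F_2$, the number of possibilities for $\cL_i$ is bounded in terms of $N$. By \eqref{eq:8N}, so is the number of classes. Induct downward from $X_N=0$.
\end{proof}

\subsection{A field of morphisms}

From now on $N=4p$. Multiplication makes the field $\F_{2^p}$ a $p$-dimensional space of $p\times p$ matrices over $k$ in which every nonzero element is invertible.

\begin{lemma}\label{lem:field}
To each rank one $F\in\Sh(\lambda)$ one can associate $A_F,B_F\in\Sh(\lambda^{(N)})$ and a linear map $\F_{2^p}\to\Hom^0(A_F,B_F)$, $a\mapsto f_a$, with the following properties.
\begin{enumerate}
\item Both sheaves have microstalk $k$ on the odd copies and $k[-1]$ on the even copies.
\item $\mu_i(f_a)=0$ for all $i$ and $a$.
\item If $a\neq0$, then $f_a\neq0$ and $\kappa(\cone f_a)=0$.
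\item If $A_F\cong A_{F'}$, then $F\cong F'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $F_1=T_\delta F$ and $F_{i+1}=c_iF_i$. By induction, $F_i$ is microsupported on the $i$th copy only, with microstalk $k$. The natural map $F_i\to F_{i+1}$ has fiber $w_i\mu_iF_i$, so $\kappa$ takes it to an isomorphism by \eqref{eq:kw}. Use these isomorphisms to identify every $\kappa F_i$ with $F_N$.

For $1\leq j\leq2p$, let
\[
G_j=F_{2j-1}\oplus F_{2j}[-1],\qquad H_j=w_{2j-1}(k),
\]
where $k$ denotes the trivial local system. Both have microstalk $k$ on the copy $2j-1$, microstalk $k[-1]$ on the copy $2j$, and no other microsupport. We have $\kappa H_j=0$ and $\kappa G_j=G$, where $G=F_N\oplus F_N[-1]$. For $j<l$, composing the natural maps gives $\tau_{jl}\colon G_j\to G_l$ with $\kappa(\tau_{jl})=\mathrm{id}_G$. Set
\[
A_F=\bigoplus_{j\leq p}G_j\oplus\bigoplus_{j>p}H_j,\qquad
B_F=\bigoplus_{j\leq p}H_j\oplus\bigoplus_{j>p}G_j .
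\]
This gives (1). For a matrix $a=(a_{lj})\in\F_{2^p}$, let $f_a$ have components $a_{lj}\tau_{j,p+l}\colon G_j\to G_{p+l}$ for $1\leq j,l\leq p$, and no others.

Each component of $f_a$ goes between sheaves microsupported on different copies, which gives (2). The map $\kappa(f_a)$ is the endomorphism $a\otimes\mathrm{id}$ of $k^p\otimes G\neq0$. It is invertible for $a\neq0$, which gives (3).

Finally, $F_1$ is the sum of those indecomposable summands of $A_F$ whose microsupport meets the first copy. So (4) follows from the Krull--Schmidt property.
\end{proof}

\section{No bound on complexity suffices}\label{sec:satellites}

Fix $m$, and put $p=h(m)+1$ and $N=4p$.

\subsection{The companions and the pattern}\label{subsec:examples}

Let $R$ be the standard Legendrian $\overline{9_{46}}$. It has two decomposable disk fillings, which induce two distinct graded normal rulings; see \cite[Example 2.8]{CNS}. For odd $n$, draw the maximal-tb $(2,n)$ torus knot with two nested left cusps, two nested right cusps, and all $n$ crossings between the lowest two of its four strands. Define
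\[
\lambda_{n,i}=T(2,n)\mathbin{\#}\underbrace{R\mathbin{\#}\cdots\mathbin{\#}R}_{i},
\]
with the summands placed from left to right. Arrange that the front in $\{x\leq1\}$ consists of the outer left cusp of $T(2,n)$ and its two branches, and that these are horizontal for $|x|\leq1$. Orient the upper branch to the right, and give the lower branch potential $0$.

The number of graded rulings is multiplicative under connected sum, and $T(2,n)$ has at least one. Hence
\begin{equation}\label{eq:many}
\lambda_{n,i}\text{ has at least $2^i$ non-isomorphic rank one sheaves.}
\end{equation}
Moreover $\lambda_{n,i}\prec_{\mathrm{dec}}\lambda_{n,j}$ for $i\leq j$. Indeed, we can create a split copy of $R$ on the right using one of its disks, attach it by one surgery, and repeat.

Next we define the pattern. Let $\lambda$ be one of these companions. Change the potential of $\lambda^{(N)}$ by one on the even copies, with the sign chosen so that the sheaves in \cref{lem:field}(1) have microstalk $k$ everywhere. Call this the \emph{alternating potential}.

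In a small rectangle in $\{x<-1\}$ that meets only the $N$ upper branches, the alternating potential takes two values $\nu$ and $\nu+1$. Perform one Reidemeister I move on each strand, upward on strands of potential $\nu$ and downward on the others. Every strand now has a left and a right cusp whose branches have potentials $\nu+1$ and $\nu$. For each $i<N$, use Reidemeister II moves to bring the right cusp on strand $i$ opposite the left cusp on strand $i+1$, and perform Legendrian surgery there.

We make these choices once, independently of $\lambda$. The result is a knot $K(\lambda)$, which is the satellite of $\lambda$ by a fixed pattern $P\subset J^1S^1$. The surgeries form an exact cobordism $\Sigma$ from $\lambda^{(N)}$ to $K(\lambda)$. It is a sphere with $N+1$ punctures, and the alternating potential extends over it. We give $K(\lambda)$ the induced potential. Note two features of the front:
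\begin{itemize}
\item in $\{x>-1\}$, it agrees with the front of $\lambda^{(N)}$;
\item in $\{x<1\}$, the front and its potential do not depend on $\lambda$, up to diffeomorphism.
\end{itemize}

Decomposable concordances are regular \cite{CET}, and satelliting preserves the relation $\prec_{\mathrm{reg}}$ \cite[Theorem 1.11]{Bre}. Therefore
\begin{equation}\label{eq:reg}
K(\lambda_{n,i})\prec_{\mathrm{reg}}K(\lambda_{n,j})\qquad\text{for } i\leq j.
\end{equation}

\subsection{Small sheaves}

Put $C=16N^3+12N+4$. Call $X\in\Sh(K(\lambda))$ \emph{small} if its microstalk is $k\oplus k[1]$ and $|\End X|\leq C$. For any concordance $L$ between two such satellites, $\Phi_L$ takes small sheaves to small sheaves.

\begin{proposition}\label{prop:cones}
For $\lambda=\lambda_{n,i}$, there are at least $2^i$ pairwise non-isomorphic rank one sheaves $A\in\Sh(K(\lambda))$ with the following property. There are a rank one sheaf $B$ and a $p$-dimensional subspace $W\subset\Hom^0(A,B)$ such that $\cone(f)$ is small for every nonzero $f\in W$.
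\end{proposition}

\begin{proof}
Applying \cref{thm:Li} to $\Sigma$ gives a fully faithful exact functor
\[
\Theta\colon\Sh(\lambda^{(N)})\times_{\Loc(\lambda^{(N)})}\Loc(\Sigma)\to\Sh(K(\lambda)),
\]
where we use the alternating potential. The microstalk of $\Theta(X,\cL)$ is the stalk of $\cL$.

Let $F\in\Sh(\lambda)$ have rank one. The microlocalizations of $A_F$ and $B_F$ are trivial local systems with stalk $k$. So we may define rank one sheaves
\[
A=\Theta(A_F,k_\Sigma),\qquad B=\Theta(B_F,k_\Sigma).
\]
By \eqref{eq:many} and \cref{lem:field}(4), this produces at least $2^i$ non-isomorphic sheaves $A$.

Morphisms in the fiber product fit into a triangle
\begin{equation}\label{eq:fiber}
\Hom\bigl((X,\cL),(X',\cL')\bigr)\to\Hom(X,X')\oplus\Hom(\cL,\cL')\to\Hom(\mu X,\mu X').
\end{equation}
By \cref{lem:field}(2), each pair $(f_a,0)$ therefore lifts to an element of $\Hom^0(A,B)$. Choose lifts for a basis of $\F_{2^p}$, and let $W$ be their span. By \cref{lem:field}(3), $W$ has dimension $p$, and each nonzero $f\in W$ lifts $(f_a,0)$ for some $a\neq0$.

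Thus $\cone(f)=\Theta(\cone f_a,\mathcal E)$, where the local system $\mathcal E$ has stalk $k\oplus k[1]$. The sheaf $\cone f_a$ is admissible and is killed by $\kappa$, so $|\End\cone f_a|\leq16N^3$ by \cref{lem:collapse}(1). The surface $\Sigma$ is homotopy equivalent to a wedge of $N$ circles, so $|\End\mathcal E|\leq4(N+1)$. The restriction of $\mathcal E$ to $\lambda^{(N)}$ has $|\End|\leq8N$. Now \eqref{eq:fiber} gives $|\End\cone(f)|\leq C$.
\end{proof}

\subsection{Counting small sheaves}

The torus knot summand is there to prevent small sheaves from seeing the companion.

\begin{lemma}\label{lem:braid}
Suppose that in some vertical slab the front of a knot $\Lambda$ consists of two horizontal strands lying above a $2$-strand braid with $n\geq40$ crossings. Then $|\End G|\geq n-39$ for every nonzero $G\in\Sh(\Lambda)$.
\end{lemma}

\begin{proof}
Let $r\geq1$ be the dimension of the microstalk. On a line, $\Hom(k_{[a,\infty)},k_{[b,\infty)})$ is $k$ for $a\leq b$ and is $0$ otherwise. On a vertical strip that meets the front in $l$ disjoint strands, $G$ is an iterated extension of $lr$ shifts of such sheaves. So on that strip
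\begin{equation}\label{eq:strip}
|\End|\leq l^2r^2 .
\end{equation}

Let $S$ be the open slab, and let $S'\subset S$ be the part below a horizontal line that separates the braid from the other two strands. Apply \eqref{eq:MV} to $S$ and a neighborhood of its complement. They overlap in two strips with four strands each, so $|\End G|_S|\leq|\End G|+32r^2$. Next apply \eqref{eq:MV} to $S'$ and a neighborhood of its complement in $S$. They overlap in a band on which $G$ is constant with stalk of dimension at most $2r$. Hence
\[
\bigl|\End(G|_{S'})\bigr|\leq|\End G|+36r^2 .
\]

Cover $S'$ by $n$ vertical slabs, each containing one crossing, so that only consecutive slabs overlap. The stalk below the braid is zero. At a crossing, the square formed by the four adjacent stalks is cartesian \cite[\S3]{STZ}. Therefore, on each slab,
\[
G\cong(V_1\otimes k_{Z_1})\oplus(V_2\otimes k_{Z_2}),\qquad |V_1|=|V_2|=r,
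\]
where $Z_1$ and $Z_2$ are the closed regions above the two strands. Because the strands cross, $\Hom(k_{Z_1},k_{Z_2})=\Hom(k_{Z_2},k_{Z_1})=0$. So $|\End|=2r^2$ on each of the $n$ slabs.

On each of the $n-1$ overlaps the strands are disjoint. Exactly one of these two $\Hom$ complexes is then nonzero, and $|\End|=3r^2$. By Mayer--Vietoris,
\[
\bigl|\End(G|_{S'})\bigr|\geq3r^2(n-1)-2r^2n=(n-3)r^2 .
\]
Combining the two estimates gives $|\End G|\geq(n-39)r^2\geq n-39$.
\end{proof}

\begin{proposition}\label{prop:count}
Let $n$ be odd and greater than $2C+48N^2+16N^3+39$. Then the number of isomorphism classes of small sheaves on $K(\lambda_{n,i})$ is bounded independently of $i$.
\end{proposition}

\begin{proof}
Write $\lambda=\lambda_{n,i}$, and let $X$ be small. Let $X^-$, $X^+$ and $X^0$ be its restrictions to $\{x<1\}$, $\{x>-1\}$ and $\{|x|<1\}$. The last region contains $2N$ horizontal strands. So $X^0$ is pulled back from a vertical line, and $|\End X^0|\leq16N^2$ as in \eqref{eq:strip}. By \eqref{eq:MV},
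\[
|\End X^+|\leq C+16N^2 .
\]

Let $\lambda^d$ be the knot whose front is the union of $\pi(\lambda)\cap\{x\geq0\}$ and its mirror image under $x\mapsto-x$. It inherits a symmetric Maslov potential. We may assume that $\delta$ was chosen small enough for $\lambda^d$ as well as for $\lambda$. Gluing $X^+$ to its mirror image along $X^0$ produces a sheaf
\[
X^d\in\Sh\bigl((\lambda^d)^{(N)}\bigr).
\]
For the potential of $\lambda^d$, its microstalks are $k\oplus k[1]$ on the odd copies and $k[-1]\oplus k$ on the even ones. So it is admissible. By \eqref{eq:MV} and \cref{lem:collapse}(1),
\[
|\End\kappa X^d|\leq|\End X^d|+16N^3\leq2C+48N^2+16N^3<n-39 .
\]
The front of $\lambda^d$ contains the braid of $T(2,n)$, so \cref{lem:braid} forces $\kappa X^d=0$.

By \cref{lem:collapse}(2), the number of possibilities for $X^d$, and hence for $X^+$, is bounded in terms of $N$. The front in $\{x<1\}$ does not depend on $i$, so \cref{lem:finite}(2) bounds the number of possibilities for $X^-$. Finally, $X$ is determined by $X^-$, $X^+$ and an isomorphism over $\{|x|<1\}$, and there are at most $2^{16N^2}$ such isomorphisms.
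\end{proof}

\subsection{Conclusion of the argument}

\begin{proof}[Proof of \cref{thm:main}]
Fix $n$ as in \cref{prop:count}. Write $K_i=K(\lambda_{n,i})$, and let $s_i$ be the number of isomorphism classes of small sheaves on $K_i$.

A fully faithful functor is injective on isomorphism classes. So by \eqref{eq:reg} and \cref{thm:Li}, the sequence $s_i$ is nondecreasing. By \cref{prop:count} it is bounded. Choose $i$ such that $s_j=s_i$ for all $j\geq i$. By \cref{lem:finite}(2), the number of rank one sheaves on $K_i$ is finite up to isomorphism. Choose $j>i$ so that $2^j$ exceeds this number, and set
\[
K_-=K_i,\qquad K_+=K_j .
\]
These are satellites of $\lambda_{n,i}\prec_{\mathrm{dec}}\lambda_{n,j}$ with the same pattern, and $K_-\prec_{\mathrm{reg}}K_+$ by \eqref{eq:reg}. They carry Maslov potentials, so they have rotation number zero.

Suppose that $K_-\prec_mK_+$, and let $L$ be the concordance given by \cref{thm:obstruction}. The functor $\Phi_L$ injects the $s_i$ small classes on $K_-$ into the $s_j=s_i$ small classes on $K_+$. Hence every small sheaf on $K_+$ extends over $L$.

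Let $A$ be any of the $2^j$ rank one sheaves on $K_+$ given by \cref{prop:cones}, with its associated $B$ and $W$. For every nonzero $f\in W$, the sheaf $\cone(f)$ is small, so it extends over $L$. Since $\dim W=p>h(m)$, \cref{thm:obstruction} shows that $A$ extends over $L$. That is, $A\cong\Phi_L(A_-)$ for a rank one sheaf $A_-$ on $K_-$.

Thus $K_-$ has at least $2^j$ non-isomorphic rank one sheaves. This contradicts the choice of $j$.
\end{proof}

\begin{proof}[Proofs of \cref{cor:finite,cor:hierarchy}]
For \cref{cor:finite}, take $m$ to be the largest complexity in the list. For \cref{cor:hierarchy}, let $m\geq4$ and take $K_\pm$ as in \cref{thm:main}. A regular concordance between them is a single local move of some complexity $m'$, so $K_-\prec_{m'}K_+$ although $K_-\not\prec_mK_+$. Their companions are related by $\prec_4$, and hence by $\prec_m$.
\end{proof}

\section{Fillings and growth of complexity}\label{sec:questions}

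The proof of \cref{thm:main} uses a negative end with many sheaves. It gives no information when the negative end is empty or is the unknot.

\begin{question}
Is there an $m$ such that every Lagrangian slice knot $\Lambda$ satisfies $U\prec_m\Lambda$, where $U$ is the maximal-tb unknot? More generally, does some finite list of local moves produce a filling of every fillable link?
\end{question}

The index $i$ in the proof was chosen by a stabilization argument, and we have not estimated it.

\begin{question}
For regularly concordant knots, how fast can the least $m$ with $K_-\prec_mK_+$ grow in terms of the size of a front for $K_+$?
\end{question}

\end{document}
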